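# A group in which every infinite set is a set of recurrence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely generated nonamenable group in which the difference set of every piecewise syndetic set is cofinite. Every minimal action of this group is topologically mixing, and every ergodic probability-preserving action is mixing. This disproves Bergelson's conjectured characterization of amenability by sets of recurrence, and gives an infinite discrete group with the Howe–Moore property. We also answer Protasov's problem on difference sets (Kourovka Notebook 13.44) in the negative, with a nearly sharp bound.

## 1. Introduction

A subset $A$ of a group $G$ is *thick* if it contains a right translate of every finite set. It is *syndetic* if $FA=G$ for some finite $F$, and *piecewise syndetic* if $FA$ is thick for some finite $F$.

Jin proved that the sum of two sets of integers of positive Banach density is piecewise syndetic. Beiglböck, Bergelson and Fish [BBF] extended this to amenable groups. Di Nasso, Goldbring, Jin, Leth, Lupini and Mahlburg [DGJLLM] bounded the density of the witnesses and the number of translates needed. Björklund and Fish [BF] obtained versions for general countable groups using stationary densities.

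We study how far the behaviour of product sets and return times really depends on amenability. Call $R\subseteq G\setminus\{1\}$ a set of *measurable recurrence* if, for every probability-preserving action and every set $E$ of positive measure, $E\cap gE$ has positive measure for some $g\in R$. Call it a set of *topological recurrence* if, for every minimal action on a compact space and every nonempty open $U$, the set $U\cap gU$ is nonempty for some $g\in R$. We settle three problems.

* **Bergelson's conjecture** ([Be]; restated as open in 2026 in [KS]). A countable group is amenable if and only if every set of measurable recurrence is a set of topological recurrence. The forward implication is classical. Nonabelian free groups behave as predicted, as their boundary actions show.
* **The discrete Howe–Moore problem** (see [Sc], [CCLTV]). Is there an infinite discrete group for which every unitary representation without invariant vectors has coefficients vanishing at infinity? Howe and Moore [HM] proved this property for connected simple Lie groups with finite centre and their analogues over local fields. To my knowledge, no infinite discrete example was known.
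* **Protasov's problem** (1995; see [BRS]). If a group is partitioned into $n$ sets, do $n$ left translates of $AA^{-1}$ cover it for some cell $A$? This holds for amenable groups and for $n\le3$.

**Theorem A.** *There is an infinite finitely generated group $G$ with property (T), hence nonamenable, such that:*

1. *If $A,B\subseteq G$ and $FA\cap FB$ is thick for some finite $F$, then $AB^{-1}$ is cofinite. In particular, $AA^{-1}$ is cofinite for every piecewise syndetic $A$.*
2. *Every minimal action of $G$ on a compact space is topologically mixing.*
3. *Every unitary representation of $G$ without nonzero invariant vectors has coefficients vanishing at infinity. In particular, every ergodic probability-preserving action is mixing.*
4. *Every infinite subset of $G\setminus\{1\}$ is a set of both measurable and topological recurrence.*

A finite set is never a set of measurable recurrence, as the Bernoulli shift shows. So part 4 disproves Bergelson's conjecture.

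For Protasov's problem, let $P(n)$ be the least number of translates that suffices for all groups and all partitions into $n$ sets. Put $\varphi(n)=\max_{0<k<n}\sum_{j<n-k}k^j$. Banakh, Ravsky and Slobodianiuk [BRS] proved $P(n)\le\varphi(n+1)$ and $P(4)\le5$. No lower bound above $n$ was known.

**Theorem B.** *Let $2\le k<n$ and $m=k-1+\sum_{j=0}^{n-k-1}k^j$. The free group $\Gamma$ of countably infinite rank has a partition $A_1,\dots,A_n$ such that $FA_iA_i^{-1}\ne\Gamma$ for every $i$ and every $F$ with $|F|\le m$.*

Thus the answer is negative for every $n\ge4$, and $P(4)=5$. Moreover $\varphi(n)<P(n)\le\varphi(n+1)$, so $P(n)=n^{(1-o(1))n}$.

**Methods.** The group in Theorem A is a limit of hyperbolic groups, as in Olshanskii's work [Ol]. Mapping randomly labelled expanders into groups is Gromov's idea [Gr, AD], and choosing labels by the local lemma is Osajda's [Osa]. The new difficulty is to handle all infinite subsets in countably many steps. We do this by preserving one family of operator norm bounds throughout the construction. Sections 2–6 prove Theorem A. Section 7 proves Theorem B and is independent of them.

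**Notation.** From now on, a *measure* on a group is a finitely supported probability measure, and $\mu_F$ is the uniform measure on $F$. If $G$ acts on $\Omega$, then $\|\nu\|_\Omega$ is the norm of $\nu$ acting on $\ell^2(\Omega)$. We use two classical facts.

* The norm $\|\nu\|_G$ can only increase on passing to a quotient group.
* If $C\le G$ is amenable, then $\|\nu\|_{G/C}=\|\nu\|_G$. In particular, every coset of $C$ has $\nu$-mass at most $\|\nu\|_G$.

## 2. Reduction to two properties

**Lemma 1.** *For $0<\theta<1$ and $M\ge1$ there are a free group $\Phi$ with finite basis $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_M$ and finite-index normal subgroups $\Phi_1\supseteq\Phi_2\supseteq\cdots$, with quotients $Q_m$, such that:*

1. *all indices $[\Phi_1:\Phi_m]$ are odd;*
2. *the girth $g_m$ of $\mathrm{Cay}(Q_m,\Sigma)$ tends to infinity, and $\log|Q_m|=O(g_m)$;*
3. *for each $i$ and all maps $f,h$ from $Q_m$ to the unit ball of a Hilbert space,*
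$$\bigl|\mathbb E_{x\in Q_m,\,\sigma\in\Sigma_i}\langle f(x\sigma),h(x)\rangle-\langle\mathbb Ef,\mathbb Eh\rangle\bigr|\le\theta.\tag{1}$$

*Proof.* We use the Lubotzky–Phillips–Sarnak graphs [Lu, §§7.3–7.4]. Take distinct primes $p,q\equiv1\pmod4$ with $p$ a square modulo $q$. There is a free group $\Lambda$ of rank $(p+1)/2$ with compatible quotients $Q_m=\mathrm{PSL}_2(\mathbb Z/q^m)$. Their Cayley graphs have girth at least $2\log_p q^m$, and their adjacency operators have norm at most $2\sqrt p$ on functions of mean zero.

Fix a basis element $t$ of $\Lambda$. Let $S$ consist of the other basis elements and their inverses, and put
$$\Sigma_i=t^{2i-1}St^{-2i}.$$
The union of these sets freely generates a subgroup $\Phi$. Indeed, take a $t$-labelled path on $0,\dots,2M$ and add an edge from $2i-1$ to $2i$ for each element of $S$. This labelled graph is folded.

On mean-zero functions on $Q_m$, averaging over $\Sigma_i$ has norm at most $(2\sqrt p+2)/(p-1)$. This is at most $\theta$ for large $p$, which gives (1) and shows that $\Phi$ maps onto $Q_m$. Let $\Phi_m$ be the kernel. The girth has decreased by a factor of at most $4M$, and $[\Phi_1:\Phi_m]$ is a power of $q$. ∎

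Fix these data for each $(\theta,M)$. A *$\theta$-realization* of measures $\nu_1,\dots,\nu_M$ on $G$ is a map $\iota:Q_m\to G$, for some $m$, such that
$$\iota(x)^{-1}\iota(x\sigma)\in\operatorname{supp}\nu_i\qquad(x\in Q_m,\ \sigma\in\Sigma_i).$$

**Theorem C.** *There are constants $\rho(\theta,M)>0$ and an infinite finitely generated group $G$ with property (T) such that:*

**(I)** *For rational $\theta\in(0,1)$, any measures $\nu_1,\dots,\nu_M$ with $\|\nu_i\|_G<\rho(\theta,M)$ have a $\theta$-realization.*

**(II)** *If $F,F'\subseteq G$ both have $k$ elements, then $\|\mu_F*\delta_s*\mu_{F'}\|_G\le3/\sqrt k$ for all but finitely many $s\in G$.*

*Proof of Theorem A from Theorem C.*

**Part 3.** Let $\pi$ have no nonzero invariant vectors. We may assume its space is separable. Suppose the elements $s_n$ are distinct and $\pi(s_n)\to T$ weakly. We must show $T=0$.

Fix $g\in G$, unit vectors $v,w$, and a rational $\theta\in(0,1)$. Choose $k$ with $3/\sqrt k<\rho(\theta,2)$. Choose a $k$-set $F$ far along the sequence, then a $k$-set $F'$ much farther along, and then $s=s_n^{-1}$ with $n$ larger still. Three applications of weak convergence give
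$$|\langle\pi(asb)v,w'\rangle-\langle TT^*Tv,w'\rangle|\le\theta$$
for all $a\in F$, $b\in F'$ and $w'\in\{w,\pi(g)^{-1}w\}$.

By (II) and (I), for large $n$ the measures $\nu_1=\mu_F*\delta_s*\mu_{F'}$ and $\nu_2=\delta_g*\nu_1$ have a $\theta$-realization $\iota$. Apply (1) for $i=1,2$ to $f(x)=\pi(\iota(x))v$ and $h(x)=\pi(\iota(x))w$. This yields
$$|\langle TT^*Tv,w\rangle-\langle\pi(g)TT^*Tv,w\rangle|\le4\theta.$$
Hence $TT^*Tv$ is invariant for every $v$. So $TT^*T=0$, and therefore $T=0$.

**Part 1.** We show that $AB^{-1}$ meets every infinite set $S$. Since $G$ is nonamenable, no representation of the reduced algebra $C_r^*(G)$ has a nonzero $G$-invariant vector. By part 3, the elements of $S$ tend to zero in the weak topology of the Banach space $C_r^*(G)$. By Mazur's theorem, $S$ supports measures $\nu$ with $\|\nu\|_G$ arbitrarily small.

Take a rational $\theta<|F|^{-2}$. For a suitable such $\nu$, property (I) gives a $\theta$-realization $\iota$ of the $|F|^2$ measures
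$$\delta_f*\nu*\delta_{f'^{-1}}\qquad(f,f'\in F).$$
Translating $\iota$ on the left, we may assume $\iota(x)^{-1}\in FA\cap FB$ for all $x$.

Choose $f,f'$ such that $\{x:\iota(x)^{-1}\in fA\}$ and $\{y:\iota(y)^{-1}\in f'B\}$ both have density at least $1/|F|$ in $Q_m$. By (1), an edge of type $(f,f')$ runs from the first set to the second. Its label $\iota(x)^{-1}\iota(y)$ lies in both $fAB^{-1}f'^{-1}$ and $fSf'^{-1}$.

**Part 2.** Given nonempty open sets $U,V$ and a point $x$, the sets $A=\{g:gx\in U\}$ and $B=\{g:gx\in V\}$ are syndetic. Every $s\in AB^{-1}$ satisfies $U\cap sV\ne\emptyset$.

**Part 4.** Topological recurrence follows from part 2. For a probability-preserving action, let $\Pi$ be the projection onto invariant functions. By part 3, the measure of $E\cap gE$ tends to $\|\Pi1_E\|^2>0$ as $g\to\infty$. ∎

## 3. Hyperbolic preliminaries

We write $(x\cdot y)_o$ for the Gromov product. In a $\delta$-hyperbolic graph, $\delta$ is taken large enough for both thin triangles and Gromov's inequality. We use the Morse lemma, the local-to-global principle for quasigeodesics, and the following standard facts [CDP].

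**(H1)** If $t$ is an isometry and $(x\cdot tx)_o\ge r$, with $r$ an integer, then $t$ moves the vertex of $[o,x]$ at distance $r$ from $o$ by at most a constant depending only on $\delta$ and $d(o,to)$.

**(H2)** There are $c,c'$, depending only on $\delta$, with the following properties. An isometry of finite order moves some vertex by at most $c$. If it moves both ends of a geodesic by at most $c$, it moves every vertex of that geodesic by at most $c'$. An isometry is loxodromic if and only if some power $h$ satisfies $d(o,h^2o)>d(o,ho)+c$.

**(H3)** Fix $\delta$, quasigeodesic constants and $C$. There is $D$ such that for every integer $\ell\ge1$ the following holds when $R$ is large enough. If quasigeodesics $\gamma,\gamma'$ start within $C$ of $o$ and their endpoints have Gromov product at least $R$ at $o$, then
$$d(\gamma(i),\gamma'(i'))\le D\quad\text{for some }i,i'\text{ with }\max(i,i')=\ell.$$

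For (H3), the Morse lemma puts $\gamma(\ell)$ near some $\gamma'(i')$. If $i'>\ell$, apply it again to $\gamma[0,\ell]$ and $\gamma'[0,i']$. Note that $D$ does not depend on $\ell$.

Let $\mathcal C$ be the class of infinite hyperbolic groups with property (T) that have no element of order two, and in which every nontrivial element of finite order has finite centralizer. It contains the torsion-free cocompact lattices of $\mathrm{Sp}(2,1)$.

In a group in $\mathcal C$, centralizers of nontrivial elements are amenable. Every infinite virtually cyclic subgroup is cyclic, since it has no involution and no nontrivial finite normal subgroup. Hence every element of infinite order lies in a malnormal quasiconvex infinite cyclic subgroup, namely its maximal elementary subgroup.

For $k$-sets $F,F'$, write
$$\nu_s=\mu_F*\delta_s*\mu_{F'},\qquad \Delta=(F^{-1}F\cup F'F'^{-1})\setminus\{1\}.$$
Call $(F,F',E)$ a *protected triple* in $G$ if $E$ is finite, every element of $\Delta$ has finite order, and
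$$\|\nu_s\|_G<3/\sqrt k\qquad\text{for all }s\notin E.$$

**Lemma 2.** *Let $G$ act on $\Omega$. Suppose $U,V\subseteq\Omega$ satisfy $U\cap tU=V\cap tV=\emptyset$ for all $t\in\Delta$, and $s(\Omega\setminus V)\subseteq U$. Then $\|\nu_s\|_\Omega\le2/\sqrt k$.*

*Proof.* As operators, $s=s1_V+1_Us1_{\Omega\setminus V}$. The sets $aU$, $a\in F$, are disjoint, so $\|\mu_F1_U\|\le k^{-1/2}$. The sets $b^{-1}V$, $b\in F'$, are disjoint, so $\|1_V\mu_{F'}\|\le k^{-1/2}$. ∎

For an action on a hyperbolic graph, put $O_R(z)=\{x:(x\cdot z)_o\ge R\}$. Since $(sx\cdot so)_o+(x\cdot s^{-1}o)_o=d(o,so)$, we have
$$d(o,so)\ge2R,\quad x\notin O_R(s^{-1}o)\quad\Longrightarrow\quad sx\in O_R(so).\tag{2}$$

**Lemma 3.** *Let $G$ act on a $\delta$-hyperbolic graph. Suppose*
$$(x\cdot tx)_o<r\quad\text{for all vertices }x\text{ and all }t\in\Delta.\tag{3}$$
*Then $\|\nu_s\|_G\le2/\sqrt k$ whenever $d(o,so)\ge2(r+\delta)$.*

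*Proof.* By Gromov's inequality, each $O_{r+\delta}(z)$ is disjoint from its translates by elements of $\Delta$. Pull these sets back to $G$ by the orbit map, and apply (2) and Lemma 2. ∎

Suppose $G\in\mathcal C$ and all elements of $\Delta$ have finite order. For $t\in\Delta$, the displacement $|x^{-1}tx|$ tends to infinity with $x$, because $t$ has finite centralizer. By (H1), condition (3) holds in the Cayley graph for some $r$. Thus **$(F,F',E)$ is protected for some finite $E$.**

## 4. Dehn filling preserves protection

Let $G\in\mathcal C$, and let $H$ be a nontrivial malnormal quasiconvex free subgroup. Then $G$ is hyperbolic relative to $H$ [Bo], and $H\ne G$ by property (T).

Choose a finite generating set of $G$ containing one of $H$. The *cusped graph* $X$ of [GM] has vertex set $G\times\mathbb N_0$. It has the Cayley edges at depth $0$, the vertical edges, and an edge from $(g,j)$ to $(gh,j)$ whenever $h\in H$ and $0<|h|_H\le2^j$. It is locally finite and hyperbolic. The sets $gH\times\mathbb N_0$ are its *horoballs*, which we identify with the points of $G/H$. Put $o=(1,0)$.

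Let $N_1\supseteq N_2\supseteq\cdots$ be normal subgroups of $H$ of finite odd index, with trivial intersection. Put
$$\bar G_m=G/\langle\!\langle N_m\rangle\!\rangle,\qquad X_m=X/\langle\!\langle N_m\rangle\!\rangle.$$

We use the Dehn filling theorem in the following form. For all large $m$:

* $H/N_m$ embeds in $\bar G_m$, the group $\bar G_m$ is hyperbolic relative to it, and the quotient map is injective on any prescribed finite set [Osi, Theorem 1.1; GM].
* $X$ and the cusped graphs $X_m$ of the quotients are $\delta$-hyperbolic, with $\delta$ independent of $m$ [AGM, Proposition 2.3; see Appendix B there for groups with torsion].

Since $H/N_m$ is finite, $\bar G_m$ is hyperbolic. Injectivity on finite sets also implies that any fixed ball about $o$ in $X$ maps isometrically onto the corresponding ball of $X_m$ for large $m$. We call this *local agreement*.

**Proposition 4.** *For all large $m$ we have $\bar G_m\in\mathcal C$. If $(F,F',E)$ is protected in $G$ and*
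$$\|\nu_s\|_{G/H}<3/\sqrt k\qquad\text{for all }s\notin E,\tag{4}$$
*then its image is protected in $\bar G_m$ for all large $m$.*

*Proof.* **Step 1: displacement.** Let $t\in G\setminus\{1\}$ have finite order. It preserves no horoball, since $H$ is torsion-free, so it moves vertices of depth $j$ by at least $2j$. As its centralizer is finite, $d(x,tx)\to\infty$ when $x\to\infty$ in $X$.

**Step 2: $\bar G_m\in\mathcal C$.** By (H2) and local agreement, each element of $G$ that is loxodromic on $X$ has loxodromic image for large $m$. Such elements exist, so $\bar G_m$ is infinite. Property (T) passes to quotients.

An involution in $\bar G_m$ would move some vertex by at most $c$. If that vertex has depth greater than $c$, the involution preserves its horoball. This is impossible, because the stabilizer has odd order. Otherwise the involution is conjugate to the image of an element $g$ of a fixed finite subset of $G$. For large $m$ this forces $g^2=1$, which is also impossible.

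Suppose that, for infinitely many $m$, some $t_m\ne1$ of finite order has infinite centralizer. Translate a vertex moved at most $c$ by elements of this centralizer. By (H2), we obtain arbitrarily long geodesics, with ends at a fixed depth, on which $t_m$ has displacement at most $c'$. Since $H/N_m$ is finite, these geodesics contain depth-zero vertices arbitrarily far from both ends.

Conjugate such a vertex to $o$. Along a subsequence, $t_m$ is then the image of a single $g\in G\setminus\{1\}$. By local agreement and local finiteness, $g$ has bounded displacement along a bi-infinite geodesic of $X$. So $g$ is loxodromic or has finite order. The first is impossible because $t_m$ has finite order. The second contradicts Step 1.

**Step 3: for every measure $a$ on $G$,**
$$\limsup_{m\to\infty}\|a\|_{\bar G_m}\le\|a\|_{G/H}.\tag{5}$$
Write $\check a(g)=a(g^{-1})$. Fix $j$ and put $b=(\check a*a)^{*j}$. Elements of its support move $o$ by at most $jL$, where $L$ depends only on $a$. Let $m$ be large.

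For $x\in\bar G_m$, choose a geodesic from $o$ to $xo$. Lift its initial segment of length $jL$ (all of it, if shorter) to $X$ by local agreement. Let $Z(x)\subseteq G/H$ be the set of horoballs within distance $\delta$ of this lift. A $\delta$-ball in $X$ meets at most $K$ horoballs, for a constant $K$: deep balls meet only one, and the other balls form finitely many orbits. Thus $|Z(x)|\le K(jL+1)$.

For $g\in\operatorname{supp}b$, consider the triangle with vertices $o,go,gxo$. Its internal points on $[o,gxo]$ and $g[o,xo]$ are $\delta$-close, and lie within $jL$ of $o$ and $go$ respectively. By local agreement,
$$Z(gx)\cap gZ(x)\ne\emptyset.$$

For a nonnegative unit vector $\xi\in\ell^2(\bar G_m)$, define
$$\zeta(p)=\Bigl(\sum_{x:\,p\in Z(x)}\xi(x)^2\Bigr)^{1/2}\qquad(p\in G/H).$$
Then $\|\zeta\|^2\le K(jL+1)$. By Cauchy–Schwarz, $\sum_x\xi(x)\xi(gx)\le\sum_p\zeta(p)\zeta(gp)$. Averaging over $g$ with respect to $b$ gives
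$$\|a\|_{\bar G_m}^{2j}\le K(jL+1)\,\|a\|_{G/H}^{2j}.$$
Let $m\to\infty$, take $2j$-th roots, and let $j\to\infty$. This proves (5).

**Step 4: protection.** By Step 1, choose $r$ so that every $t\in\Delta$ moves every vertex at distance $r$ from $o$ by more than the constant in (H1). By local agreement this remains true in $X_m$. So (3) holds in $X_m$ for all large $m$, with the same $r$ and $\delta$.

Lemma 3 now handles every $s\in\bar G_m$ with $d(o,so)\ge2(r+\delta)$. The remaining elements outside the image of $E$ come from a fixed finite subset of $G\setminus E$. They are handled by (4) and (5). ∎

## 5. Inserting expanders

**Proposition 5.** *For each $\theta,M$ there is $\rho=\rho(\theta,M)>0$ with the following property. Let $G\in\mathcal C$, and let $\tau_1,\dots,\tau_M$ be measures with $\|\tau_i\|_G\le\rho$. Given finitely many protected triples and a finite subset of $G$, there is a quotient in $\mathcal C$ in which that subset embeds, those triples remain protected, and the images of the $\tau_i$ have a $\theta$-realization.*

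It is essential that $\rho$ does not depend on $G$.

*Proof.* Use the data of Lemma 1. Let $d=2|\Sigma|$, and let $\Theta=\mathrm{Cay}(Q_n,\Sigma)$, where $n$ will be chosen last. Put $\ell_*=\lfloor g_n/10\rfloor$. All paths below are non-backtracking.

Label each edge $(x,x\sigma)$, $\sigma\in\Sigma_i$, independently with law $\tau_i$. Give the reversed edge the inverse label. Write $\omega(P)$ for the product of the labels along a path $P$. If $|P|\le\ell_*$, its edges are distinct, so
$$\Pr[\omega(P)\in Y]\le\rho^{|P|}\tag{6}$$
for every coset $Y$ of an amenable subgroup. This includes singletons.

Lift the labels to the Cayley tree of $\Phi$. Let $\iota(x)$ be the product along the path from $1$ to $x$. Then
$$\iota(hx)=\iota(h)\iota(x)\qquad(h\in\Phi_n,\ x\in\Phi).\tag{7}$$
We will choose the labels so that $\iota$ is injective on $\Phi_n$, and $H=\iota(\Phi_n)$ is quasiconvex, malnormal, and satisfies (4) for each given triple. This suffices. Apply Proposition 4 with $N_m=\iota(\Phi_m)$, $m\ge n$. By (7), $\iota$ descends to a realization $Q_m\to\bar G_m$.

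### Step 1: repetitions are unlikely

Let $P,P'$ be paths with $\ell=\max(|P|,|P'|)\le\ell_*$, and let $u,u'\in G$. Say that $P,P'$ form a *$(u,u')$-repetition* if
$$\omega(P)=u\,\omega(P')\,u'$$
and, whenever the $i$th vertex of $P$ equals the $i'$th vertex of $P'$,
$$\omega(P[0,i])\ne u\,\omega(P'[0,i']).\tag{8}$$
We claim this has probability at most $\rho^{\ell/3}$.

By symmetry, assume $|P|=\ell$. The union of the two paths is a forest. If they share no edge, condition on the labels of $P'$ and use (6). Otherwise write $P=P_1JP_2$, where $J$ is their common subpath. If $P_1$ or $P_2$ has length at least $\ell/3$, condition on all other labels and use (6).

In the remaining case $|J|\ge\ell/3$. Condition on the labels outside $J$, and put $y=\omega(J)$.

* If both paths traverse $J$ in the same direction, the equation has the form $y^{-1}vy=v'$ with $v,v'$ fixed. Here $v\ne1$ by (8). So $y$ lies in a fixed coset of the centralizer of $v$.
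* If they traverse it in opposite directions, the equation has the form $yv'y=v$, or $(yv')^2=vv'$. If $vv'=1$, then $yv'=1$, since $G$ has no involutions. Otherwise $yv'$ centralizes $vv'$.

In each case (6) proves the claim.

### Step 2: the events to be avoided

We make the following choices in order. None of the constants depends on $n$.

Choose $\alpha>0$ so that the ball of radius $\alpha\ell$ in $G$ has at most $2^\ell$ elements for every $\ell$. The first bad events are:

**(a)** $|\omega(P)|\le\alpha|P|$, for a path with $2\le|P|\le\ell_*$.

Labels have bounded length. So if (a) is avoided and $n$ is large, the local-to-global principle makes $\iota$ a quasi-isometric embedding of the tree, with constants independent of $n$. Then $\iota$ is injective on $\Phi_n$, and $H$ is free and quasiconvex. Call a left translate of the image of a tree geodesic a *track*. Let $C_0$ be a Morse constant for tracks, large enough also to bound the Hausdorff distance between bi-infinite tracks with the same ends.

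Choose $r$ so that (3) holds in the Cayley graph of $G$, with $o=1$, for all the given triples. Let $\delta$ be a hyperbolicity constant of this graph. Choose $C\ge C_0$ with the following property: a track whose endpoints have Gromov product less than $r+\delta$ at $1$ contains a vertex $y_0$ such that $|y_0|\le C$ and $|ty_0|\le C$ for all $t$ in the sets $\Delta$.

Take $D\ge2C$ as in (H3). Choose $\ell_1\ge2$ so that there are at most $2^{\ell_1}$ pairs $(u,u')$ with $|u|,|u'|\le D$. The next bad events are that $P,P'$ form a $(u,u')$-repetition for some such pair, where either:

**(b)** $P,P'$ start at the same vertex and $\max(|P|,|P'|)=\ell_1$; or

**(c)** $\max(|P|,|P'|)=\ell_*$.

Choose $R>r+2\delta$ so that (H3) applies with $\ell=\ell_1$ and Gromov product at least $R-\delta$.

Consider the finitely many measures $a=\nu_s$ arising from the given triples with $s\notin E$ and $|s|<2R$. For each, put
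$$b=(1-\eta)\,\check a*a+\eta\beta,$$
where $\beta$ is uniform on a symmetric generating set. Since $\|a\|_G^2<9/k$ and $G$ is nonamenable, we can choose $\eta>0$ and $z\le1$ with
$$\|b\|_G<z<9(1-\eta)/k.\tag{9}$$
The Green function $\mathcal G=\sum_{j\ge0}z^{-j}b^{*j}$ is strictly positive and lies in $\ell^2(G)$.

Ancona's inequality ([An]; see also [Go]) applies to symmetric finitely supported generating measures on nonelementary hyperbolic groups. It gives a constant $C_1$ such that
$$\mathcal G(x^{-1}y)\le C_1\,\mathcal G(x^{-1}w)\,\mathcal G(w^{-1}y)\tag{10}$$
whenever $w$ is within $C_0$ of a geodesic $[x,y]$. Take one $C_1$ for all these Green functions. Choose $\ell_2\ge2$ with $d^{\ell_2}>C_1$ and $2^{\ell_2}\ge\sum_{\mathcal G}\|\mathcal G\|_2^2$. The last bad events are:

**(d)** $|P|=\ell_2$ and $\mathcal G(\omega(P))>d^{-2\ell_2}$ for one of these functions $\mathcal G$.

Finally, take $n$ large enough for the local-to-global principle and for $\ell_*\ge\max(\ell_1,\ell_2)$.

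### Step 3: all bad events can be avoided

The *order* of an event is the length $\ell$ of its longest path. An event of order $\ell$ depends on at most $2\ell$ edges. Its probability is at most $(2d^4\rho^{1/3})^\ell$. For (a)–(c) this follows from (6) and Step 1. For (d), use (6) and the fact that $\mathcal G$ exceeds $d^{-2\ell}$ at no more than $\|\mathcal G\|_2^2d^{4\ell}$ points.

Each edge is involved in at most $A^\ell$ events of order $\ell$, where $A$ depends only on $(\theta,M)$. For (a), (b) and (d) this is a count of paths in a $d$-regular graph. For (c) there is an extra factor $|Q_n|$, and $\log|Q_n|=O(\ell_*)$ by Lemma 1.

Give an event $B$ of order $\ell$ the weight $x_B=(2A)^{-\ell}$. The weights at any edge sum to at most $\sum_{\ell\ge2}2^{-\ell}=1/2$. Hence, taking the product over events that share an edge with $B$,
$$x_B\prod_{B'\sim B}(1-x_{B'})\ge(8A)^{-\ell}.$$
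Set $\rho=(16Ad^4)^{-3}$. The right side is then at least $\Pr[B]$. By the Lovász local lemma, some labelling avoids every bad event. Fix one.

### Step 4: $H$ is malnormal

Suppose $1\ne h\in H\cap gHg^{-1}$. Then $\iota(\Phi)$ and $g\iota(\Phi)$ contain $h$-invariant bi-infinite tracks, which are $C_0$-close. By (H3), they have subtracks whose corresponding endpoints are $D$-close, the longer having exactly $\ell_*$ edges.

Their projections $P,P'$ to $\Theta$ satisfy $\omega(P)=u\omega(P')u'$, where $u,u'$ are the endpoint differences and $|u|,|u'|\le D$. Since (c) is avoided, (8) fails. This says that $\iota(x)=g\iota(x')$ for two tree vertices $x,x'$ above the same vertex of $\Theta$. By (7), $g\in H$.

### Step 5: condition (4) for $|s|\ge2R$

For $w\in G$, let $U(w)$ be the set of cosets $gH$ for which $g\iota(\Phi)$ meets $O_R(w)$. By (2), $s$ maps the complement of $U(s^{-1})$ into $U(s)$. By Lemma 2, it suffices to show that $gH$ and $tgH$ cannot both lie in $U(w)$ when $t\in\Delta$.

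If they did, there would be $y,y'\in g\iota(\Phi)$ with $(y\cdot ty')_1\ge R-\delta$. Since $(y'\cdot ty')_1<r$, Gromov's inequality gives $(y\cdot y')_1<r+\delta$. So the track from $y$ to $y'$ contains a vertex $y_0$ as in the choice of $C$.

Let $\gamma,\gamma'$ be its two parts, running from $y_0$ to $y$ and to $y'$. Apply (H3) to $\gamma$ and $t\gamma'$. We obtain paths $P,P'$ in $\Theta$ with the same initial vertex and maximum length $\ell_1$, such that
$$\omega(P)=u\omega(P')u',\qquad u=y_0^{-1}ty_0\ne1,\qquad |u|,|u'|\le D.$$
These paths meet only along a common initial segment, so $u\ne1$ implies (8). This is an event (b), a contradiction.

### Step 6: condition (4) for $|s|<2R$, $s\notin E$

Take the corresponding $a,b,z,\mathcal G$. By (10) and the avoidance of (d), a tree vertex $x$ with $j\ell_2\le|x|<(j+1)\ell_2$ satisfies
$$\mathcal G(\iota(x))=O\bigl((C_1d^{-2\ell_2})^j\bigr).$$
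There are $O(d^{j\ell_2})$ such vertices, and $C_1d^{-\ell_2}<1$. Therefore $\sum_{h\in H}\mathcal G(h)<\infty$.

For fixed $x\in G$, the ratio $\mathcal G(hx)/\mathcal G(h)$ is bounded. So
$$\psi(Hx)=\sum_{h\in H}\mathcal G(hx)$$
is a finite positive function on $H\backslash G$. It satisfies $\sum_gb(g)\psi(Hxg)\le z\psi(Hx)$. Since $b$ is symmetric, the Schur test gives $\|b\|_{G/H}\le z$. Thus $(1-\eta)\|a\|_{G/H}^2\le z$, and (9) gives (4). ∎

## 6. Proof of Theorem C

Start with $G_0\in\mathcal C$ and an empty list of protected triples. Enumerate the following countably many tasks and perform them in turn. Data in $G_0$ are always interpreted in the current quotient.

**For each pair of nonempty finite sets $F,F'\subseteq G_0$.** First make every element of $\Delta$ have finite order, one element at a time. For an element of infinite order, apply Proposition 4 to its maximal cyclic subgroup $H$, with $N_m$ of index $3^m$. Condition (4) holds for all listed triples because $H$ is amenable. Then, if the images of $F,F'$ have equal size, add a protected triple $(F,F',E)$ to the list. One exists by the end of Section 3.

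**For each rational $\theta\in(0,1)$ and each finite list of rational-valued measures on $G_0$.** If their images satisfy the hypothesis of Proposition 5, apply it.

The list of triples is finite at each stage, and every quotient is chosen to preserve all of them, including the sizes of $F$ and $F'$. We also require $G_n\to G_{n+1}$ to be injective on the ball of radius $n$. The direct limit $G$ is then infinite. As a quotient of $G_0$, it is finitely generated and has property (T).

To prove (I), perturb the measures to have rational values without changing their supports, and lift them to $G_0$. Their norms in every $G_n$ are at most their norms in $G$. So their task produced a realization, which descends to $G$.

To prove (II), lift $F,F'$ to $k$-sets in $G_0$. Their task produced a triple $(F,F',E)$ that stayed protected. If $s\in G$ is outside the image of $E$, a lift of $\nu_s$ has norm less than $3/\sqrt k$ in all later $G_n$. Any matrix coefficient of $\nu_s$ between finitely supported vectors in $\ell^2(G)$ is reproduced in $G_n$ for large $n$. Hence $\|\nu_s\|_G\le3/\sqrt k$.

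This proves Theorem C, and with it Theorem A. ∎

## 7. Proof of Theorem B

Put $p=n-k$. Consider the list of $n$ weights consisting of $1,k,\dots,k^{p-1}$ and $k$ copies of $k^p$. Their sum is
$$W=k^{p+1}+m-k+1.$$
Call $x\in\mathbb N_0^n$ *light* if $w\cdot x<W$ for some ordering $w$ of these weights. A light vector has a zero coordinate, and any smaller vector is light.

**Splitting property.** *If $u+v$ is light, then for every $i$ at least one of $u+e_i$ and $v+me_i$ is light.*

Let $w$ witness that $u+v$ is light. If $w\cdot v\ge w_i$, then $u+e_i$ is light. Otherwise $w\cdot v\le k^p-1$, and $v$ vanishes at all coordinates of weight at least $w_i$. Give coordinate $i$ the weight $1$, and multiply each weight smaller than $w_i$ by $k$. This is another ordering of the same list. In it, $v+me_i$ has weight at most $k(k^p-1)+m=W-1$. This proves the property.

Let $\mathcal X\subseteq\{1,\dots,n\}^\Gamma$ be a closed set of colourings of a group $\Gamma$, invariant under right translation. Call it *flexible* if, whenever finite sets $L_1,\dots,L_n\subseteq\Gamma$ have light size vector $(|L_j|)_j$, some colouring in $\mathcal X$ avoids colour $j$ on $L_j$ for every $j$. A flexible set is nonempty. The set of all colourings is flexible, because some $L_j$ is empty.

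**Extension.** Let $\mathcal X$ be flexible, let $F\subseteq\Gamma$ have at most $m$ elements, and fix a colour $i$. Put $\Gamma'=\Gamma*\langle g\rangle$ with $g$ of infinite order. Let $\mathcal X'$ consist of the colourings $c$ of $\Gamma'$ such that, for every $x\in\Gamma'$:

* the colouring $\gamma\mapsto c(\gamma x)$ of $\Gamma$ belongs to $\mathcal X$;
* if $c(g^{-1}x)=i$, then colour $i$ does not occur on $F^{-1}x$.

The second condition says exactly that $g\notin FA_iA_i^{-1}$, where $A_i=c^{-1}(i)$. The set $\mathcal X'$ is closed and right-invariant. We claim it is flexible.

The cosets $\Gamma x$ are the vertices of a Bass–Serre tree, with one edge from $\Gamma x$ to $\Gamma g^{-1}x$ for each $x\in\Gamma'$. The condition on this edge can be met in either of two ways. We can forbid $i$ at $g^{-1}x$, at cost $e_i$ to its head. Or we can forbid $i$ on $F^{-1}x$, at cost at most $me_i$ to its tail.

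Given sets $L_j$ with light size vector, take any finite subtree containing their cosets. Cut an edge. Let $u$ and $v$ count the prohibitions on its head side and its tail side. By the splitting property, we can add one of the two costs so that both sides are light. Repeat within each component until no edge remains.

Each coset now carries a light family of prohibitions, so it can be coloured using $\mathcal X$. This meets all conditions in the finite subtree. Compactness proves the claim.

Start with the trivial group and all its colourings. Repeat the extension countably many times, arranging that every pair $(F,i)$ appearing at some stage is eventually treated. The union of the groups is free of countably infinite rank. By compactness, it has a colouring satisfying the conditions of every stage. Its colour classes have the required property. If some are empty, subdivide the others, which preserves that property. ∎

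## References

[AGM] I. Agol, D. Groves, J. F. Manning, *Residual finiteness, QCERF and fillings of hyperbolic groups*, Geom. Topol. 13 (2009).

[An] A. Ancona, *Positive harmonic functions and hyperbolicity*, in Lecture Notes in Math. 1344 (1988).

[AD] G. Arzhantseva, T. Delzant, *Examples of random groups*, preprint (2008).

[BRS] T. Banakh, O. Ravsky, S. Slobodianiuk, *On partitions of G-spaces and G-lattices*, arXiv:1303.1427.

[BBF] M. Beiglböck, V. Bergelson, A. Fish, *Sumset phenomenon in countable amenable groups*, Adv. Math. 223 (2010).

[Be] V. Bergelson, *Ergodic Ramsey theory—an update*, in London Math. Soc. Lecture Note Ser. 228 (1996).

[BF] M. Björklund, A. Fish, *Product set phenomena for countable groups*, Adv. Math. 275 (2015).

[Bo] B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).

[CCLTV] R. Cluckers, Y. de Cornulier, N. Louvet, R. Tessera, A. Valette, *The Howe–Moore property for real and p-adic groups*, Math. Scand. 109 (2011).

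[CDP] M. Coornaert, T. Delzant, A. Papadopoulos, *Géométrie et théorie des groupes*, Lecture Notes in Math. 1441 (1990).

[DGJLLM] M. Di Nasso, I. Goldbring, R. Jin, S. Leth, M. Lupini, K. Mahlburg, *High density piecewise syndeticity of product sets in amenable groups*, arXiv preprint (2015).

[Go] S. Gouëzel, *Local limit theorem for symmetric random walks in Gromov-hyperbolic groups*, J. Amer. Math. Soc. 27 (2014).

[Gr] M. Gromov, *Random walk in random groups*, Geom. Funct. Anal. 13 (2003).

[GM] D. Groves, J. F. Manning, *Dehn filling in relatively hyperbolic groups*, Israel J. Math. 168 (2008).

[HM] R. Howe, C. Moore, *Asymptotic properties of unitary representations*, J. Funct. Anal. 32 (1979).

[KS] I. Kousek, V. Saavedra-Araya, *Uniqueness of a topological Furstenberg system*, arXiv:2603.27899.

[Lu] A. Lubotzky, *Discrete Groups, Expanding Graphs and Invariant Measures*, Birkhäuser (1994).

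[Ol] A. Yu. Olshanskii, *On residualing homomorphisms and G-subgroups of hyperbolic groups*, Internat. J. Algebra Comput. 3 (1993).

[Osa] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020).

[Osi] D. Osin, *Peripheral fillings of relatively hyperbolic groups*, Invent. Math. 167 (2007).

[Sc] K. Schmidt, *Asymptotic properties of unitary representations and mixing*, Proc. London Math. Soc. 48 (1984).
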